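# C\*-superrigidity of amenable wreath products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb Z\wr G$ is determined, among all discrete groups, by its reduced C\*-algebra whenever $G$ is infinite, finitely generated, residually finite and amenable. The same holds for the lamplighter group $\mathbb Z/2\wr\mathbb Z$. This answers the question of whether amenable icc C\*-superrigid groups exist. We also classify the algebras $C^*(F\wr\mathbb Z)$ for all finite groups $F$ and show that they have real rank one, which settles the two questions left open by Flores, Pooya and Valette.

## 1. Results

A discrete group $\Gamma$ is *C\*-superrigid* if $C^*_r(H)\cong C^*_r(\Gamma)$ implies $H\cong\Gamma$ for every discrete group $H$.

The previously known infinite amenable examples are the torsion-free abelian groups [Sc], certain virtually abelian groups [CKRTW, CLMW], the finitely generated torsion-free two-step nilpotent groups [ER], and the free nilpotent groups [Om]. All of these are virtually nilpotent. Non-amenable examples, beginning with [CI], are obtained through von Neumann algebras. That method cannot apply to amenable groups with infinite conjugacy classes (icc), since they all have the same von Neumann algebra [Co]. The existence of an amenable icc C\*-superrigid group is recorded as open in [ACF, §1]. Curda, Hua and Slutsky recently found torsion-free groups that are not C\*-superrigid [CHS].

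**Theorem A.** *Let $G$ be an infinite, finitely generated, residually finite, amenable group. Then $\mathbb Z\wr G$ is C\*-superrigid.*

These groups are amenable, icc and of exponential growth. They include $\mathbb Z\wr\mathbb Z$. Since $\mathbb Z\wr G$ again satisfies the hypotheses [Gru], iteration gives torsion-free solvable examples of every derived length at least two.

**Corollary.** *Every finitely generated residually finite amenable group is a retract of a finitely generated amenable icc C\*-superrigid group. There are continuum many groups of the latter kind.*

For the first statement use $\mathbb Z\wr(G\times\mathbb Z)$. For the second, there are continuum many such $G$ [Gri], while a countable group has only countably many finitely generated subgroups.

For finite lamp groups $F$, Flores, Pooya and Valette [FPV] computed the K-theory of $C^*(F\wr\mathbb Z)$, which does not depend on $F$. They classified these algebras for abelian $F$ and showed that the real rank is $1$, $2$ or $3$. They asked for the general classification and for the exact real rank.

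**Theorem B.** *Let $F$ and $F'$ be nontrivial finite groups.*

1. *If $F$ is abelian, then $F\wr\mathbb Z$ is C\*-superrigid if and only if $|F|$ is squarefree.*
2. *$C^*(F\wr\mathbb Z)\cong C^*(F'\wr\mathbb Z)$ if and only if $\mathbb CF\cong\mathbb CF'$.*
3. *$C^*(F\wr\mathbb Z)$ has real rank one.*

The proof of Theorem A has four stages. Finite-dimensional representations produce an abelian normal subgroup $N$ of the unknown group $H$ (§§3–4). Finitely supported lamp configurations identify $H/N$ with $G$ (§5). Winding numbers define an embedding $H\to\mathbb Z\wr G$ (§6). Chern numbers show that it is onto (§7). Theorem B is proved independently in §§8–10.

## 2. Conventions

For a group $L$, write $\hat L=\operatorname{Hom}(L,\mathbb T)$, with identity component $\hat L^\circ$. If $L\lhd H$ has finite index and $\chi\in\hat L$, then $\operatorname{Ind}_L^H\chi$ restricts on $L$ to $\bigoplus_{h\in H/L}h\chi$. It determines the orbit of $\chi$, and it is irreducible exactly when that orbit is free.

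For a separable unital C\*-algebra $A$, let $\mathcal R_k$ be the space of equivalence classes of unital $k$-dimensional representations. It carries the quotient topology of pointwise convergence and is compact and metrizable.

Suppose that $C_r^*(H)\cong C^*(\Gamma)$, with $\Gamma$ countable and amenable. Then $H$ is countable, and it is amenable because $C_r^*(H)$ has a character. After twisting by a character of $\Gamma$, we may assume that the two trivial representations agree. We always do this, write
$$A=C^*(\Gamma)=C^*(H),$$
and regard both groups as groups of unitaries in $A$.

In §§3–7, $G$ is as in Theorem A and $\Gamma=\mathbb ZG\rtimes G$. Thus $A=C(X)\rtimes G$, where $X=\mathbb T^G$ and $(gx)(s)=x(g^{-1}s)$. An element $m\in\mathbb ZG$ corresponds to the function $v_m(x)=x^m=\prod_sx(s)^{m(s)}$. Write $\mathbf 1$ for the identity of $X$, and $z_s$ for the configuration equal to $z$ at $s$ and to $1$ elsewhere. Put
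$$J=C_0(X\setminus\{\mathbf 1\})\rtimes G=\ker(A\to C^*(G)).$$
The elements $g(v_m-1)$ span a dense subspace $J_0$ of $J$.

For $x\in X$, represent $A$ on $\ell^2(G)$ by
$$\pi_x(\varphi)\delta_s=\varphi(sx)\delta_s,\qquad \pi_x(g)\delta_s=\delta_{gs}.\tag{1}$$
The unitaries $R_g\delta_s=\delta_{sg^{-1}}$ satisfy $R_g\pi_xR_g^*=\pi_{gx}$. If $x$ has trivial stabilizer, then $\pi_x$ is irreducible and determines the orbit of $x$.

## 3. Finite-dimensional representations

The first lemma is the classical commutator argument of Frobenius and Bieberbach.

**Lemma 3.1.** *Let $S\le U(d)$ be amenable as a discrete group. Any two elements of $S$ at distance less than $1/2$ from the scalars $\mathbb T$ commute.*

*Proof.* By the Tits alternative [Ti], $\mathbb TS$ is virtually solvable. So the identity component $S_0$ of its closure is a torus. Let $a,b\in\mathbb TS$ be at distance less than $1/2$ from $1$. On the Lie algebra of $S_0$, the operator $\operatorname{Ad}a-1$ preserves a lattice and has norm less than $1$. It is therefore nilpotent. It is also semisimple, so $a$ centralizes $S_0$.

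Put $b_0=b$ and $b_{i+1}=[a,b_i]$. Then $\|b_{i+1}-1\|\le2\|a-1\|\|b_i-1\|$. Hence $b_i\in S_0$ for large $i$, and then $b_i$ commutes with $a$.

Suppose that $b_{i+1}$ commutes with $a$. Then so does $b_iab_i^{-1}$. Each spectral projection $P$ of $a$ thus commutes with $b_iPb_i^{-1}$ and is at distance less than $1$ from it. The two projections are equal, so $b_i$ commutes with $a$. Descend to $i=0$. ∎

Let $\Lambda\lhd G$ have finite index $k\ge6$, and put $Q=G/\Lambda$. View $\mathbb T^Q$ as the set of $\Lambda$-fixed points in $X$. The character group of $\mathbb ZG\rtimes\Lambda$ is $\mathbb T^Q\times\hat\Lambda$. Its identity component
$$T=\mathbb T^Q\times\hat\Lambda^\circ$$
is an open subgroup and a torus, since $\Lambda$ is finitely generated. For $\tau\in T$, let $\pi^Q_\tau$ be the induced representation of $\Gamma$. For $\tau=x\in\mathbb T^Q$, it acts on $\ell^2(Q)$ by the formulas (1).

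**Proposition 3.2.** *Let $L$ be the kernel of $\pi^Q_{\mathbf 1}$ in $H$. There are an isomorphism $\theta:Q\to H/L$ and a $\theta$-equivariant homeomorphism $\psi:T\to\hat L^\circ$ such that $\psi(\mathbf 1)=1$ and*
$$\pi^Q_\tau\cong\operatorname{Ind}_L^H\psi(\tau)\qquad(\tau\in T).$$

*Proof.* The map $\tau\mapsto\pi_\tau^Q$ embeds $T/Q$ in $\mathcal R_k$. Each nontrivial element of $Q$ fixes a subtorus of $\mathbb T^Q$ of codimension at least $k/2\ge3$. Thus the set $U\subset\mathbb T^Q$ of points with trivial stabilizer is connected and dense. The set $\mathcal M=(U\times\hat\Lambda^\circ)/Q$ is a connected manifold of irreducible representations, dense in $T/Q$.

Moreover, $\mathcal M$ is open in $\mathcal R_k$. Indeed, a representation close to a member of $\mathcal M$ has $k$ distinct eigenlines for $C(X)$, and the finitely many generators of $G$ permute them in the same way. It is therefore induced from a nearby character of $\mathbb ZG\rtimes\Lambda$.

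*Step 1: an open part of $\mathcal M$ lies in one family of representations of $H$.* Consider the following data: a nonempty connected open set $W\subset\mathcal M$, a finite-index subgroup $L\le H$, and a continuous family $(\rho_\pi)_{\pi\in W}$ of $d$-dimensional representations of $L$ with $\pi\cong\operatorname{Ind}_L^H\rho_\pi$. Such data exist with $L=H$. Choose them with $d$ minimal. Each $\rho_\pi$ is irreducible. Step 2 will show that this $L$ is the group in the statement.

Let $\mathcal A_\pi$ be the algebra generated by the elements of $\rho_\pi(L)$ at distance less than $1/2$ from $\mathbb T$. By Lemma 3.1 it is a commutative \*-algebra, and $\rho_\pi(L)$ normalizes it. Take a point where its dimension $r$ is maximal, and a basis there consisting of products of generators. The corresponding products remain a basis at nearby points.

On a small connected neighbourhood, the $r$ minimal projections of $\mathcal A_\pi$ therefore vary continuously. The group $L$ permutes them transitively, by permutations independent of $\pi$. So $\rho_\pi$ is locally induced from a continuous family of dimension $d/r$. Minimality gives $r=1$.

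Consequently each $\rho_\pi(l)$ is either scalar or at distance at least $1/2$ from $\mathbb T$. The kernel of the projective representation $L\to PU(d)$ thus has finite index. It is independent of $\pi$, because $W$ is connected. Nearby homomorphisms from a finite group to a compact Lie group are conjugate. Hence, for a fixed irreducible $\rho$, the set $W$ lies in the image of
$$\Phi:\hat L\to\mathcal R_k,\qquad\Phi(\chi)=\operatorname{Ind}_L^H(\rho\otimes\chi).$$

*Step 2: this family contains $T/Q$.* We claim that $\Phi$ is locally injective on the open set $O=\Phi^{-1}(\mathcal M)$. Otherwise there are $\chi_i\neq\chi_i'$, both tending to some $\chi\in O$, with $\Phi(\chi_i)=\Phi(\chi'_i)$. Only finitely many characters $\eta$ satisfy $\rho\otimes\eta\cong\rho$. For large $i$, therefore, $\rho\otimes\chi_i$ and $\rho\otimes\chi_i'$ are inequivalent constituents of $\Phi(\chi_i)|_L$. In the limit, $\rho\otimes\chi$ occurs twice in $\Phi(\chi)|_L$. By Frobenius reciprocity, this contradicts the irreducibility of $\Phi(\chi)$.

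Cover $O$ by countably many open sets $O_i$ such that $\Phi$ is injective on each compact set $\overline{O_i}$. By Baire's theorem, some $\Phi(\overline{O_i})$ contains a nonempty open set $W'\subset W$. Then $O_i\cap\Phi^{-1}(W')$ is a nonempty open subset of $\hat L$ homeomorphic to an open subset of $W'$. By homogeneity, $\hat L$ is a manifold of dimension $\dim T$, and hence a compact Lie group.

By invariance of domain, $\Phi(O)$ is open in $\mathcal M$. It is also closed in $\mathcal M$, since $\hat L$ is compact. So $\Phi(\hat L)$ contains $\mathcal M$ and its closure $T/Q$.

In particular, $\pi^Q_{\mathbf 1}=\Phi(\chi)$ for some $\chi$. This representation contains the trivial one, so $\rho\otimes\chi$ is trivial. We may therefore take $\rho=1$, and $\pi^Q_{\mathbf 1}\cong\ell^2(H/L)$. Its commutant has dimension $k=[H:L]$. So $L$ has $k$ double cosets, and is normal. Thus $L$ is the kernel of $\pi^Q_{\mathbf 1}$.

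*Step 3: the two tori agree.* Put $Q'=H/L$ and $T'=\hat L^\circ$. Since $T$ is connected, $T/Q\subset T'/Q'$ inside $\mathcal R_k$. Let $T_f$ and $T_f'$ be the sets of points with trivial stabilizer. They correspond to the irreducible representations.

By the principal orbit theorem, $T'_f/Q'$ is a connected manifold, dense in $T'/Q'$. Its subset $T_f/Q$ is closed, and is open by invariance of domain. Hence
$$T_f/Q=T'_f/Q',\qquad T/Q=T'/Q'.$$
The singular parts also agree, so $T'\setminus T'_f$, like $T\setminus T_f$, has codimension at least three.

It follows that $\pi_1(T)$ and $\pi_1(T')$ are free abelian normal subgroups of finite index in $\pi_1(T_f/Q)$. The quotients $Q$ and $Q'$ act faithfully on them. Each subgroup is therefore the centralizer of their intersection, so they coincide. The two coverings are thus isomorphic. This gives $\theta$ and an equivariant homeomorphism $\psi:T_f\to T'_f$.

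A small ball about any $\tau\in T$ meets $T_f$ in a connected set. So the cluster set of $\psi$ at $\tau$ is connected. It lies in a finite fibre of $T'\to T'/Q'$, and is therefore a point. Thus $\psi$ extends continuously, and so does its inverse. Finally $\psi(\mathbf 1)=1$, because $\pi^Q_{\mathbf 1}$ contains the trivial representation. ∎

The idea in Step 3 of recovering crystallographic data from the topology of the spectrum goes back to [CKRTW].

## 4. The base subgroup

Choose finite-index normal subgroups $\Lambda_1\supset\Lambda_2\supset\cdots$ of $G$ with trivial intersection and $[G:\Lambda_1]\ge6$. We also require $\Lambda_1$ to lie in the subgroup generated by all squares, which has finite index. Put $Q_j=G/\Lambda_j$ and $\pi^j=\pi^{Q_j}$. Let $T_j,L_j,\theta_j,\psi_j$ be as in Proposition 3.2. The $L_j$ decrease. Set
$$N=\bigcap_jL_j,\qquad G'=H/N.$$

For $x\in\mathbb T^{Q_j}$, the restriction $\pi_x^j|_N$ is the sum of the characters $\psi_j(qx)|_N$ over $q\in Q_j$. For $n\in N$, let
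$$w_j(n)\in H^1(\mathbb T^{Q_j};\mathbb Z)=\mathbb ZQ_j$$
be the class of the map $x\mapsto\psi_j(x)(n)$.

**Lemma 4.1.**

1. *$N$ is abelian, and $J=\ker(C^*(H)\to C^*(G'))$.*
2. *Each $w_j:N\to\mathbb ZQ_j$ is onto. If $w_j(n)=0$ for all large $j$, then $n=1$.*
3. *There are $r_j\in Q_1$ such that, for all $n\in N$, the image of $w_j(n)$ in $\mathbb ZQ_1$ is $r_jw_1(n)$.*

*Proof.* (1) The representation $\pi^j_{\mathbf 1}$ is the regular representation of both $Q_j$ and $H/L_j$. Its normalized traces converge to the faithful canonical traces of $C^*(G)$ and of $C^*(G')$. So both kernels equal $\bigcap_j\ker\pi^j_{\mathbf 1}$.

Similarly, the normalized traces of $\pi^j_x$, averaged over $x\in\mathbb T^{Q_j}$, converge to the canonical trace of $\Gamma$. So for every $j_0$, the $\pi^j_x$ with $j\ge j_0$ form a faithful family. Each $\pi^j_x(N)$ is abelian, hence so is $N$.

(2) The representation $\pi^j_\tau$ kills $J$ exactly when $\tau\in\{\mathbf 1\}\times\hat\Lambda_j^\circ$. By (1), $\psi_j$ carries this subtorus onto the annihilator $S$ of $N$ in $\hat L_j^\circ$. In particular $S$ is connected.

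By Pontryagin duality, the image of $N$ in $H^1(\hat L_j^\circ)$ is the kernel of restriction to $H^1(S)$. Under $\psi_j^*$ this becomes the kernel of $H^1(T_j)\to H^1(\hat\Lambda_j^\circ)$, which is $\mathbb ZQ_j$. So $w_j$ is onto. Also, if $w_j(n)=0$, then every character in $\hat L_j^\circ$ kills $n$, and $\pi^j_x(n)=1$ for all $x$. Now use faithfulness.

(3) Let $x\in\mathbb T^{Q_1}$ have trivial stabilizer in $Q_1$. Since $\pi^1_x$ is contained in $\pi^j_x$, we have $\psi_1(x)|_{L_j}=\psi_j(rx)$ for some $r\in Q_1$. This $r$ is unique, as $\psi_j$ is injective. Such points $x$ form a connected dense set, so one $r=r_j$ works for all $x\in\mathbb T^{Q_1}$. Take classes in $H^1$. ∎

In particular, $C^*(N)=C(\hat N)$ and $C_0(\hat N\setminus\{1\})\subset J$.

## 5. Identifying $H/N$

### Finite configurations

For finite $E\subset G$, let $\mathbb T^E\subset X$ consist of the configurations supported in $E$. For $x\in\mathbb T^E$, define $x^{(j)}\in\mathbb T^{Q_j}$ by $x^{(j)}(q)=\prod_{s\in q}x(s)$.

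Choose transversals for the $Q_j$ that eventually contain each finite subset of $G$. They embed $\ell^2(Q_j)$ in $\ell^2(G)$, and we extend operators by zero. For $a\in J$, the following statements hold uniformly in $x,y\in\mathbb T^E$.

* **(L1)** $\pi_x(a)$ is compact and norm-continuous in $x$, and $\pi_{\mathbf 1}(a)=0$.
* **(L2)** $\|\pi^j_{x^{(j)}}(a)-\pi_x(a)\|\to0$ as $j\to\infty$.
* **(L3)** $\|\pi_{x\cdot sy}(a)-\pi_x(a)-\pi_{sy}(a)\|\to0$ as $s\to\infty$ in $G$.
* **(L4)** Suppose $q_j\in Q_j$, and each $g\in G$ satisfies $q_j\ne g\Lambda_j$ for large $j$. Then $\|\pi^j_{x^{(j)}\cdot q_jy^{(j)}}(a)\|\to\max(\|\pi_x(a)\|,\|\pi_y(a)\|)$.

Indeed, $\pi_x(g(v_m-1))\delta_t=((tx)^m-1)\delta_{gt}$ vanishes unless $t\in\operatorname{supp}(m)E^{-1}$. So for $a\in J_0$, (L1) is clear and the limits are eventually equalities. The general case follows by density.

Let $\Omega_E$ be the set of points of $\mathbb T^E$ with trivial stabilizer, and let $\Omega=\bigcup_E\Omega_E$. Continuity on $\Omega$ means continuity on each $\Omega_E$. A compact subset of $\Omega$ means a compact subset of some $\Omega_E$.

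We take $|E|\ge8$. The complement of $\Omega_E$ in $\mathbb T^E$ is the union of the fixed sets of the elements of $EE^{-1}\setminus\{e\}$. These are subtori of codimension at least $|E|/2\ge4$. By general position, $\Omega_E$ is connected and has the same $H^1$ and $H^2$ as $\mathbb T^E$. Also, every map from a circle or a two-torus to $\mathbb T^E$ is homotopic into $\Omega_E$.

For finitely supported $x$, let $O_x$ be the set of nontrivial points in the spectrum of $\pi_x|_{C(\hat N)}$. By (L1), it is closed and discrete in $\hat N\setminus\{1\}$, with finite multiplicities. Also by (L1), the set $\{1\}\cup\bigcup_{x\in C}O_x$ is compact for each compact $C\subset\mathbb T^E$.

### Labelling the eigenlines

**Lemma 5.1.** *Let $x\in\Omega_E$.*

1. *$G'$ acts freely and transitively on $O_x$. The corresponding eigenspaces are lines, and they span $\ell^2(G)$.*
2. *For each $\chi\in O_x$ there is a sequence $q_j\in Q_j$, unique up to finitely many terms, with $\psi_j(q_jx^{(j)})|_N\to\chi$. We call it the label of $\chi$.*
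3. *On a neighbourhood of $x$ in $\Omega_E$, the characters $\psi_j(q_jy^{(j)})|_N$ converge uniformly to points $\chi(y)\in O_y$. The projections onto the corresponding eigenlines converge uniformly in norm.*

*Proof.* The representation $\pi_x$ is irreducible and nonzero on $J$. By Lemma 4.1(1), $O_x$ is nonempty. Hence it is a single orbit, and its eigenspaces span. Let $\chi\in O_x$ have multiplicity $m$ and stabilizer $S\le G'$. The preimage of $S$ in $H$ acts irreducibly on the eigenspace, with $N$ acting by scalars. So $m^2\le|S|$ by Burnside's theorem.

Choose a continuous $\varphi:\hat N\to[0,1]$ equal to $1$ near $\chi$ and to $0$ near the rest of $O_x\cup\{1\}$. Choose a second function equal to $1$ on $\{0<\varphi<1\}$ and to $0$ on $O_x\cup\{1\}$. Apply (L1) and (L2) to both functions. For $y$ in a connected neighbourhood of $x$ and for large $j$, it follows that
$$\pi_y(\varphi)\quad\text{and}\quad\pi^j_{y^{(j)}}(\varphi)$$
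are projections of rank $m$.

So exactly $m$ elements $q\in Q_j$ satisfy $\varphi(\psi_j(qx^{(j)})|_N)=1$. Shrinking the support of $\varphi$ shows that these $m$ characters tend to $\chi$. Pick one such $q_j$ for each large $j$. For $g'\in S$, the sequence $\theta_j^{-1}(g'L_j)q_j$ also gives characters tending to $\chi$. Distinct elements $g'$ give eventually distinct terms. Hence $|S|\le m$.

The two inequalities force $m=|S|=1$, which proves (1) and (2). For $y$ in our neighbourhood, the unique index at which $\varphi$ takes the value $1$ remains $q_j$, by connectedness. Statement (3) follows from (L2) applied to $\varphi$ and to $n\varphi$ for $n\in N$. ∎

Thus $\pi_x\cong\operatorname{Ind}_N^H\chi$ for each $\chi\in O_x$. In particular,
$$O_x\cap O_y=\emptyset\quad\text{if }x,y\in\Omega\text{ lie in different }G\text{-orbits}.\tag{2}$$

At each point of the neighbourhood in Lemma 5.1(3), the labels that occur are exactly the sequences $\theta_j^{-1}(g'L_j)q_j$ with $g'\in G'$. Since $\Omega$ is connected, the set of labels is independent of $x$. Replace $\psi_j$ by $\tau\mapsto\psi_j(q_j\tau)$, and conjugate $\theta_j$ accordingly. We may then assume that the identity sequence is a label. Lemma 4.1 holds for these choices too. We obtain a continuous map
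$$\psi:\Omega\to\hat N,\qquad\psi(x)=\lim_j\psi_j(x^{(j)})|_N\in O_x.$$

For $g\in G$, the character $\psi(gx)\in O_{gx}=O_x$ has label $(g\Lambda_j)_j$ at $x$. It equals $g'\psi(x)$ for a unique $g'\in G'$. Comparing labels gives $\theta_j(g\Lambda_j)=g'L_j$ for large $j$. So $g'=\theta(g)$ is independent of $x$, and $\theta:G\to G'$ is an injective homomorphism.

**Lemma 5.2.** *The homomorphism $\theta$ is onto.*

*Proof.* Suppose that $g'\notin\theta(G)$. Then $q_j=\theta_j^{-1}(g'L_j)$ satisfies the hypothesis of (L4). For $s,t\in[0,1]$, put $x_s=(e^{is})_e$ and $y_t=(e^{-it})_e$, and let
$$\chi_j(s,t)=\psi_j\big(x_s^{(j)}\cdot q_jy_t^{(j)}\big)\big|_N.$$

By (L4), the paths $t\mapsto\chi_j(1,t)$ eventually lie in any given neighbourhood of the compact set $\{1\}\cup O_{x_1}\cup\bigcup_tO_{y_t}$. Their initial points tend to $\psi(x_1)$, which is isolated in this set by (2). Hence $\chi_j(1,1)\to\psi(x_1)$.

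The same argument for the paths $s\mapsto\chi_j(s,1)$ gives $\chi_j(1,1)\to g'\psi(y_1)\in O_{y_1}$. This contradicts (2). ∎

From now on we identify $G'$ with $G$, so that $\psi$ is equivariant. For $n\in N$, the numbers $\psi(gx)(n)-1$ are the eigenvalues of the compact operator $\pi_x(n-1)$. This operator and the projections onto the eigenlines are norm-continuous in $x$. Dini's theorem, applied to the norms of the tails, gives
$$\psi(gx)(n)\to1\quad\text{as }g\to\infty,\text{ uniformly on compact subsets of }\Omega.\tag{3}$$

## 6. An embedding of $H$ in $\Gamma$

Let $P_x$ be the projection onto the $\psi(x)$-eigenline of $\pi_x$. These lines form a line bundle $\mathcal E$ over $\Omega$.

**Lemma 6.1.** *The bundle $\mathcal E$ has a continuous unit section $\xi$.*

*Proof.* On a compact subset of $\Omega$, Lemma 5.1(3) identifies $\mathcal E$, for large $j$, with an eigenline bundle of the family $\pi^j_{x^{(j)}}|_{L_j}$. Its translates under $H/L_j$ are isomorphic line bundles whose sum is the trivial bundle with fibre $\ell^2(Q_j)$. Hence $c_1(\mathcal E)$ vanishes on every two-cycle. As $H^2(\Omega_E)$ is torsion-free, $\mathcal E$ is trivial on each $\Omega_E$.

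For $E\subset E'$, the set $\Omega_E$ is closed in $\Omega_{E'}$, and $H^1(\Omega_{E'})\to H^1(\Omega_E)$ is onto. So unit sections extend from $\Omega_E$ to $\Omega_{E'}$. Exhaust $G$ by finite sets. ∎

Let $\Omega^*\subset\Omega$ consist of the configurations with at least two nontrivial coordinates. It is path-connected and $G$-invariant. If $x\in\Omega^*\cap\mathbb T^E$ and $s\notin EE^{-1}E$, then $xz_s\in\Omega$ for every $z\in\mathbb T$.

**Lemma 6.2.** *The section $\xi$ can be chosen with the following property. For each $x\in\Omega^*$, the loop*
$$\lambda_{x,s}(z)=\langle\xi(xz_s),\xi(x)\rangle$$
*has modulus tending uniformly to $1$ as $s\to\infty$, and has winding number zero for all but finitely many $s$.*

*Proof.* Fix $x\in\Omega^*$. By (2), we can choose $\varphi$ as in the proof of Lemma 5.1, for $\chi=\psi(x)$, so that it also vanishes on every $O_{z_e}$. Then $\pi_{z_s}(\varphi)=0$. By (L3), $\pi_{yz_s}(\varphi)\to P_y$, uniformly in $z$ and in $y$ near $x$.

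The vector $\xi(yz_s)$ is an eigenvector of $\pi_{yz_s}(\varphi)$ with eigenvalue $\varphi(\psi(yz_s))$. This eigenvalue is close to $0$ or $1$, is continuous in $z$, and equals $1$ at $z=1$. It is therefore always close to $1$. Thus $|\lambda_{y,s}|\to1$, uniformly for $y$ in compact subsets of $\Omega^*$.

Fix $x_0\in\Omega^*$. Let $\nu(s)$ be the winding number of $\lambda_{x_0,s}$, and put $\nu(s)=0$ at the finitely many $s$ where this is undefined. Joining $x$ to $x_0$ by a path shows that $\lambda_{x,s}$ has winding number $\nu(s)$ for all but finitely many $s$. Replace $\xi(x)$ by $\prod_sx(s)^{-\nu(s)}\,\xi(x)$. ∎

A continuous function $c:\Omega\to\mathbb T$ has a degree $\deg c\in\mathbb Z^G$. This is the unique $m$ such that $c$ is homotopic to $x\mapsto x^m$ on every $\Omega_E$.

Let $h\in H$ have image $g\in G$. The vector $R_g\xi(g^{-1}x)$ lies in the $g^{-1}\psi(x)$-eigenline of $\pi_x$. So there is a continuous $c_h:\Omega\to\mathbb T$ with
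$$\pi_x(h)R_g\,\xi(g^{-1}x)=c_h(x)\,\xi(x).$$
Direct computation gives $c_{hh'}(x)=c_h(x)c_{h'}(g^{-1}x)$. Hence $b(h)=\deg c_h$ satisfies
$$b(hh')=b(h)+g\,b(h').$$

The function $b(h)$ has finite support. To see this, fix $x\in\Omega^*$. As $s\to\infty$, we have $\pi_{xz_s}(h)\to\pi_x(h)$ strongly, uniformly in $z$; this is clear for elements of $\mathbb C\Gamma$, and so holds on $A$. Together with Lemma 6.2, it gives
$$c_h(xz_s)-c_h(x)\,\lambda_{g^{-1}x,\,g^{-1}s}(z)\,\overline{\lambda_{x,s}(z)}\longrightarrow0$$
uniformly in $z$. So $b(h)(s)=0$ for all but finitely many $s$.

We have constructed a homomorphism
$$f:H\to\Gamma,\qquad f(h)=(b(h),g).$$
It induces the identity on $G$. Its restriction to $N$ is a $G$-equivariant homomorphism $w:N\to\mathbb ZG$, where $w(n)$ is the degree of $x\mapsto\psi(x)(n)$.

**Lemma 6.3.** *The map $w$ is injective, and $w(N)$ maps onto $\mathbb ZQ_1$.*

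*Proof.* Fix $n\in N$. We show that $w_j(n)$ is the image of $w(n)$ in $\mathbb ZQ_j$ for large $j$. Let $\gamma$ be a loop in $\Omega_E$ homotopic in $\mathbb T^E$ to $z\mapsto z_e$. The coefficients of $w(n)$ and $w_j(n)$ are the winding numbers of the eigenvalue loops $\psi(g\gamma)(n)$ and $\psi_j(q\gamma^{(j)})(n)$.

By (3), there is a finite $D\subset G$ with $|\psi(g\gamma)(n)-1|<1$ for $g\notin D$. For large $j$, the set $D$ injects into $Q_j$, and the loops indexed by $D$ have the same winding numbers on both sides, by Lemma 5.1(3). By that lemma and (L2), $\pi^j_{\gamma^{(j)}}(n-1)$ has norm less than $2$ on the complement of the eigenlines indexed by $D$. So the remaining loops avoid $-1$ and do not wind. This proves the claim.

Injectivity now follows from Lemma 4.1(2). Choose $r\in Q_1$ with $r_j=r$ for infinitely many $j$. By Lemma 4.1(3), the image of $w(n)$ in $\mathbb ZQ_1$ is $rw_1(n)$, and $w_1$ is onto. ∎

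## 7. The embedding is onto

Let $p:X\to\hat N$ be dual to $w$, so that $p(x)(n)=x^{w(n)}$. Choose lifts $\tilde s\in H$ of the elements $s\in G$, with $\tilde e=1$. Realize $\operatorname{Ind}_N^H\chi$ on $\ell^2(G)$ by
$$\sigma_\chi(h)\delta_s=\chi\big((\widetilde{gs})^{-1}h\tilde s\big)\,\delta_{gs},$$
where $g$ is the image of $h$. This is strongly continuous in $\chi$. We use the following observation twice.

$(*)$ Suppose a representation of $H$ has a $\chi$-eigenvector $v$ for $N$ whose translates $\tilde sv$ form an orthonormal basis. Then $\delta_s\mapsto\tilde sv$ identifies it with $\sigma_\chi$.

Call a continuous map $\chi$ from a compact space $\Sigma$ to $\hat N$ *tame* if, for each $n\in N$, we have $(s\chi)(n)\to1$ uniformly on $\Sigma$ as $s\to\infty$. The elements $n-1$ generate the ideal $J$. So a tame map defines a homomorphism $\sigma_\chi:J\to C(\Sigma,\mathcal K)$, where $\mathcal K$ denotes the compact operators. The map $p$ is tame on each $\mathbb T^E$. By (3), $\psi$ is tame on compact subsets of $\Omega$.

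**Lemma 7.1.** *On any compact $C\subset\Omega$, there is a tame homotopy from $p$ to $\psi$.*

*Proof.* By the definition of $w$, we can write
$$\psi(x)(n)=p(x)(n)\,e^{i\ell(x,n)},$$
with $\ell(\cdot,n):\Omega\to\mathbb R$ continuous. Let $x_t=(e^{it})_e$ for $0<t\le1$. By (L1), we may normalize $\ell$ so that $\ell(x_t,n)\to0$ as $t\to0$. Then $\ell(x,\cdot)$ is a homomorphism.

Enlarge $C$ so that it is connected and contains $x_1$, and put $C'=C\cup\{x_t:0<t\le1\}$. By (3), and by (L1) for small $t$, we have $e^{i\ell(x,s^{-1}n)}\to1$ uniformly on $C'$ as $s\to\infty$. Since $C'$ is connected, the normalization forces $\ell(x,s^{-1}n)\to0$ uniformly. So $p(x)e^{ir\ell(x,\cdot)}$, for $0\le r\le1$, is a tame homotopy. ∎

**Lemma 7.2.** *For every $g\in G$, the element $g-g^{-1}$ of $\mathbb ZG$ lies in $w(N)$.*

*Proof.* Assume $g\ne e$. Pull back the Bott class of $C_0(\mathbb T^2\setminus\{(1,1)\})$ along $x\mapsto(x(g),x(e))$. This gives a class $\beta\in K_0(J)$. For a homomorphism $\eta:J\to C(\mathbb T^2,\mathcal K)$, let $\operatorname{ch}(\eta)\in\mathbb Z$ be the first Chern number of $\eta_*\beta$. This number is unchanged by homotopy. It is also unchanged by conjugation with a strongly continuous family of unitaries, since such a family is a unitary multiplier.

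For $s\in G$, define $\iota_s:\mathbb T^2\to X$ by $\iota_s(\zeta,z)=\zeta_sz_e$. By (1), $\operatorname{ch}(\pi_{\iota_s})$ is the sum over $t\in G$ of the degrees of the maps
$$(\zeta,z)\mapsto\big((\zeta_{ts}z_t)(g),\,(\zeta_{ts}z_t)(e)\big).$$
The degree is $1$ if $(t,s)=(e,g)$, is $-1$ if $(t,s)=(g,g^{-1})$, and is $0$ otherwise. So $\operatorname{ch}(\pi_{\iota_s})$ is the coefficient of $s$ in $g-g^{-1}$.

Within some $\mathbb T^E$, homotope $\iota_s$ to a map $\iota$ into $\Omega_E$. Using $(*)$ with $v=\xi(x)$, and then Lemma 7.1, we get
$$(g-g^{-1})(s)=\operatorname{ch}(\pi_\iota)=\operatorname{ch}(\sigma_{\psi\iota})=\operatorname{ch}(\sigma_{p\iota})=\operatorname{ch}(\sigma_{p\iota_s}).\tag{4}$$

It remains to show that these numbers are the coefficients of a single element of $w(N)$. For $(\chi,z)\in\hat N\times\mathbb T$, put
$$\sigma_{\chi,z}(h)=\pi_{z_e}(v_{b(h)})\,\sigma_\chi(h).$$
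This is a representation of $H$, by the cocycle identity for $b$. By $(*)$ with $v=\delta_e$, it is conjugate to $\sigma_{\chi\,p(z_e)}$ through a strongly continuous family of unitaries.

Since $b(h)$ has finite support, $\sigma_{\chi,z}(h)-\sigma_{\chi,1}(h)$ belongs to $C(\hat N\times\mathbb T,\mathcal K)$. The pair $(\sigma_{\chi,z},\sigma_{\chi,1})$ is therefore a quasihomomorphism in the sense of Cuntz [Cu]. It sends $\beta$ to a class $\kappa\in K^0(\hat N\times\mathbb T)$.

The group $N$ is torsion-free by Lemma 6.3, so $\check H^1(\hat N;\mathbb Z)=N$. Let $n\in N$ be the second component of
$$c_1(\kappa)\in\check H^2(\hat N\times\mathbb T)=\check H^2(\hat N)\oplus\check H^1(\hat N).$$
The pullback of $\kappa$ along $(\zeta,z)\mapsto(p(\zeta_s),z)$ has Chern number $\pm w(n)(s)$, with a sign independent of $s$.

On this torus, both representations in the pair map $J$ into $C(\mathbb T^2,\mathcal K)$. So the pullback of $\kappa$ is the difference of the two images of $\beta$. The first has Chern number $\operatorname{ch}(\sigma_{p\iota_s})$. The second is independent of $z$ and has Chern number zero. By (4), $w(n)=\pm(g-g^{-1})$. ∎

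**Proof of Theorem A.** The left ideal $w(N)$ contains $g^2-1=g(g-g^{-1})$ for every $g\in G$. The set $\{s\in G:s-1\in w(N)\}$ is a subgroup, so it contains $\Lambda_1$. Hence $w(N)$ contains the kernel of $\mathbb ZG\to\mathbb ZQ_1$. By Lemma 6.3, $w:N\to\mathbb ZG$ is bijective. Therefore $f:H\to\mathbb Z\wr G$ is an isomorphism. ∎

## 8. Superrigidity of lamplighter groups

From now on $A=C^*(F\wr\mathbb Z)$, and $u$ is the unitary implementing the shift. We use the computation
$$K_1(A)=\mathbb Z[u]\tag{5}$$
from [FPV, Theorem 3]. Since $A=(\bigotimes_{\mathbb Z}\mathbb CF)\rtimes\mathbb Z$, the algebra $A$ depends only on $\mathbb CF$. This gives the "if" part of Theorem B(2).

**Proof of Theorem B(1).** Let $F$ be abelian of order $q$. If $q$ is not squarefree, there is an abelian group $F'\not\cong F$ of order $q$. Then $F\wr\mathbb Z$ and $F'\wr\mathbb Z$ have the same C\*-algebra but different abelianizations.

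Now let $q$ be squarefree, and suppose $A=C^*(H)$. The algebra $A$ is the crossed product of the full shift on $q$ symbols. So its irreducible $k$-dimensional representations form finitely many disjoint circles in $\mathcal R_k$, one for each orbit of size $k$. On each circle, $\pi\mapsto\det\pi(u)$ is a homeomorphism onto $\mathbb T$. For any unitary $v\in A$, the degree of $\pi\mapsto\det\pi(v)$ on a circle depends only on $[v]\in K_1(A)$, and is additive.

*The base is abelian.* The case $k=1$ shows that $\hat H$ is a finite union of circles. Hence $H=N\rtimes\langle t\rangle$, where $t$ has infinite order and $\hat H^\circ$ consists of the characters $\chi_z$ with $\chi_z|_N=1$ and $\chi_z(t)=z$. The class $[t]$ has degree $\pm1$ on this circle. By (5), $[t]=\pm[u]$, so $[t]$ has degree $\pm1$ on every circle.

Let $\pi$ be irreducible of dimension $k$. The group $\{z:\pi\otimes\chi_z\cong\pi\}$ is finite, say of order $r$. The twists of $\pi$ fill one of our circles, on which $[t]$ has degree $\pm k/r$. Thus $r=k$.

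So some unitary $V$ intertwines $\pi$ and $\pi\otimes\chi_\zeta$, where $\zeta=e^{2\pi i/k}$. Its spectrum is invariant under multiplication by $\zeta$, and is therefore simple. Since $V$ commutes with $\pi(N)$, the group $\pi(N)$ is abelian. Finite-dimensional representations separate the points of $A$, because $F\wr\mathbb Z$ is amenable and residually finite. Hence $N$ is abelian.

*The module structure.* Regard $N$ as a module over $R=\mathbb Z[t^{\pm1}]$. The circles of $k$-dimensional irreducible representations also correspond to the orbits of size $k$ in $\hat N$. Counting periodic points gives
$$|N/(t^k-1)N|=q^k\qquad(k\ge1).\tag{6}$$

The kernel of $C^*(H)\to C^*(H/N)$ is the common kernel of the circle of characters through the trivial one. On the lamplighter side, this ideal is generated by the projection $1-|F|^{-1}\sum_{a\in F}a$, formed in the lamp group at $0$. It is also the closure of the directed union of the kernels of $C^*(H)\to C^*(H/N_0)$, over finitely generated submodules $N_0\subset N$. A projection in such a closure lies in one of the ideals. Hence $N$ is finitely generated.

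Every maximal ideal $\mathfrak m$ of $R$ has finite residue field, and so contains some $t^k-1$. If $\mathfrak m\supset\operatorname{Ann}N$, then $N/\mathfrak mN\ne0$, and (6) gives $q\in\mathfrak m$. As $R$ is a Jacobson ring, a power of $q$ kills $N$. So $N=\bigoplus_{p\mid q}N_p$, with $|N_p/(t^k-1)N_p|=p^k$.

Thus $N_p$ is infinite, and so is $N_p/pN_p$. It follows that $N_p$ maps onto $\mathbb F_p[t^{\pm1}]$. Let $N'$ be the kernel. Multiplication by $t^k-1$ is injective on $\mathbb F_p[t^{\pm1}]$, with cokernel of order $p^k$. The snake lemma gives $N'=(t^k-1)N'$ for all $k$. Hence $N'=\mathfrak mN'$ for all $\mathfrak m$, and $N'=0$ by Nakayama's lemma. Therefore $N\cong(\mathbb Z/q)[t^{\pm1}]$ and $H\cong F\wr\mathbb Z$. ∎

## 9. Classification for all finite lamp groups

Let $\Sigma$ be the set of irreducible representations of $F$. Write $d_a$ for the dimension of $a\in\Sigma$, and $0$ for the trivial representation. Then $A=B\rtimes\mathbb Z$, where $B=\bigotimes_{\mathbb Z}\mathbb CF$ has centre $C(Y)$ with $Y=\Sigma^{\mathbb Z}$. The fibre of $B$ at $y$ is the simple algebra $B_y=\bigotimes_iM_{d_{y_i}}$. Let $\operatorname{tr}:B\to C(Y)$ be the centre-valued trace.

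Let $\Theta:A\to A'=C^*(F'\wr\mathbb Z)$ be an isomorphism preserving the trivial character. We must find a dimension-preserving bijection $\Sigma\to\Sigma'$.

**Step 1: orbits.** For a subshift $Z\subset Y$, let $I_Z$ be the ideal generated by $C_0(Y\setminus Z)$. These are exactly the ideals generated by projections. Indeed, such an ideal is invariant under the dual circle action, since homotopic projections are equivalent. It therefore comes from an invariant ideal of $B$. So $\Theta$ induces a lattice isomorphism $Z\mapsto Z'$, which fixes $\{0^\infty\}$.

A subshift has finite type exactly when it is not the intersection of a strictly decreasing sequence of subshifts. Hence $\Theta$ induces bijections $O\mapsto O'$ on each of the following classes of orbits.

* *Periodic orbits.* These are the minimal nonempty subshifts that have finite type.
* *Connecting orbits* between distinct periodic orbits $P$ and $Q$, meaning orbits asymptotic to $P$ in one direction and to $Q$ in the other. Their closures are the minimal finite-type subshifts that properly contain $P\cup Q$ and have no other periodic orbit.
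* *Homoclinic orbits*, meaning orbits of nonzero finitely supported points. Their closures are the subshifts $Z\ni0^\infty$ with $I_{\{0^\infty\}}/I_Z\cong\mathcal K$. Indeed, this condition forces $Z\setminus\{0^\infty\}$ to be a single discrete orbit.

**Step 2: orbit sums.** By the Pimsner–Voiculescu sequence, $K_0(I_Z)$ is the group of coinvariants of $K_0(B\cap I_Z)$. Let $O$ be an orbit of one of the three kinds that is a closed subset of $Y\setminus Z$. Define
$$\ell_O:K_0(I_Z)\to\mathbb Q,\qquad\ell_O([p])=\sum_{y\in O}(\operatorname{tr}p)(y),$$
for projections $p$ over $B\cap I_Z$.

This map factors through $K_0(I_Z/I_{Z\cup O})\cong K_0(B_y)\subset\mathbb Q$, where $y\in O$. That subquotient is independent of $Z$. Consequently
$$\ell_{O'}\circ\Theta_*=c_O\,\ell_O$$
for a constant $c_O>0$ independent of $Z$. We claim that $c_O=1$.

First let $O$ connect $P$ and $Q$. Consider the index map of the extension
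$$0\to I_{P\cup Q}/I_{\bar O}\to A/I_{\bar O}\to A/I_P\oplus A/I_Q\to0.$$
Let $p$ be the indicator of the union of $P$ and a half-orbit of $O$ asymptotic to $P$. The unitary $(u,1)$ lifts to $pup+1-p$. This is an isometry or a coisometry, with defect $1_{\{y\}}$ for some $y\in O$. So $\ell_O$ takes the value $\pm1$ on the index of $(u,1)$. By (5), $\Theta_*[u]=\pm[u']$. Naturality of the index gives $c_O=1$.

For $O=\{0^\infty\}$, the claim follows by evaluating on $[1]$. Let $O$ be any other periodic orbit, or a homoclinic orbit. Choose a periodic orbit $Q$ different from $O$ and $\{0^\infty\}$, and put $Z=\{0^\infty\}\cup Q$. Choose a compact open set $V\subset Y\setminus Z$ meeting $O$ exactly once, and put $\epsilon=\Theta_*[1_V]$. Then $\ell_{O'}(\epsilon)=c_O$. By the case just proved, $\ell_C(\epsilon)\in\mathbb Z$ for every orbit $C$ connecting $0^\infty$ and $Q'$.

Write $Q'$ as the orbit of $v^\infty$. The trace of a representative of $\epsilon$ depends on finitely many coordinates. So for large $k$, the number $\ell_{O'}(\epsilon)$ is the difference of the values $\ell_C(\epsilon)$ on the following two connecting orbits:

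* $0^\infty w^{k+1}v^\infty$ and $0^\infty w^kv^\infty$, if $O'$ is periodic with primitive word $w$;
* $0^\infty w0^kv^\infty$ and $0^\infty v^\infty$, if $O'$ is the orbit of $0^\infty w0^\infty$.

Thus $c_O$ is an integer. By symmetry so is $1/c_O$, which proves the claim.

**Step 3: dimensions.** For a periodic orbit, $\ell_O([1])=|O|$. So fixed points correspond to fixed points, and this gives a bijection $a\mapsto a'$ from $\Sigma$ to $\Sigma'$.

For the homoclinic orbit $O$ of $y$, put $d(O)=\prod_id_{y_i}$. A minimal projection in the corresponding subquotient $\mathcal K$ has $\ell_O$-value $1/d(O)$. Hence $d(O')=d(O)$.

Fix $a\ne0$, and let $O_k$ be the orbit of $0^\infty a^k0^\infty$. For $b\in\Sigma'\setminus\{0\}$, put $\epsilon_b=\Theta_*^{-1}[1_{\{y_0=b\}}]\in K_0(I_{\{0^\infty\}})$. The number of occurrences of $b$ in a point of $O_k'$ is
$$\ell_{O_k}(\epsilon_b)=k\,\ell_{\{a^\infty\}}(\epsilon_b)+O(1)=k\,\delta_{a',b}+O(1).$$
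Therefore $k\log d_a=\log d(O_k')=k\log d_{a'}+O(1)$, and $d_a=d_{a'}$. This proves Theorem B(2). ∎

## 10. Real rank

The real rank of $A$ is at least one, because $C(\mathbb T)$ is a quotient. For the upper bound, we must approximate each pair of self-adjoint elements by a self-adjoint pair $(a,b)$ whose column $\binom ab$ is left invertible.

Let $\alpha=\operatorname{Ad}u$, and let $B_0\subset B$ be the algebraic tensor product. Extend $\operatorname{tr}$ to matrices without normalizing. Projections over $B_0$ are compared by their centre-valued traces. The next lemma adapts the Euclidean algorithm in Rieffel's stable rank estimate [Ri].

**Lemma 10.1.** *If $E\in M_2(B_0)$ is a projection with $\operatorname{tr}E\ge3/2$, then left invertible columns are dense in $EA^2$.*

*Proof.* We first consider columns $\binom{uP+S}{C}$ with source projection $P$ and target projection $\alpha(P)\oplus Q$. Here $P,Q,S,C$ are matrices over $B_0$, and we assume
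$$\operatorname{tr}Q\ge\min(\tfrac12,\operatorname{tr}P),\qquad\operatorname{tr}\alpha(P)+\operatorname{tr}Q\ge\operatorname{tr}P.\tag{7}$$
We show that such a column is a limit of left invertible matrices over $A$ with the same source and target. We use induction on $\lceil2\max\operatorname{tr}P\rceil$; the case $P=0$ is trivial.

Perturb $C$, within a finite-dimensional algebra, to have maximal rank in every summand. Its kernel projection $P_1\le P$ satisfies
$$\operatorname{tr}P_1=(\operatorname{tr}P-\operatorname{tr}Q)_+\le(\operatorname{tr}P-\tfrac12)_+.$$
Since $P-P_1$ is a left multiple of $C$, it suffices to treat $(uP+S)P_1$. This has the same form, with $P_1$ and $Q_1=\alpha(P-P_1)$ in place of $P$ and $Q$. Condition (7) persists, because $\operatorname{tr}\alpha(P)\ge\operatorname{tr}P_1$ and $\operatorname{tr}Q_1\ge\min(\frac12,\operatorname{tr}\alpha(P))$. This completes the induction.

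Now take a column in $EA^2$. Up to approximation and right multiplication by a power of $u$, it is $T=\sum_{k=0}^rT_ku^k$, with $r\ge1$, $T_k\in EB_0^2$ and $T_r$ left invertible. Apply an isomorphism $E\cong1\oplus Q$ over $B_0$ that takes $T_r$ to $\binom10$. Then $\operatorname{tr}Q\ge1/2$.

Consider the companion matrix in the variables $\xi_0,\dots,\xi_{r-1}$, with rows
$$u\xi_k-\xi_{k+1}\quad(0\le k<r-1),\qquad T_ru\xi_{r-1}+\sum_{k<r}T_k\xi_k.$$
It has the form above, with $P=1_r$. Its Schur complement after eliminating $\xi_1,\dots,\xi_{r-1}$ is $T$. Schur complements vary continuously and inherit left invertibility. ∎

**Proof of Theorem B(3).** Let $a,b\in\sum_{|k|\le r}B_0u^k$ be self-adjoint. We first show that, after arbitrarily small real scalar perturbations, $Aa+Ab$ contains a projection $e\in B_0$ with $\operatorname{tr}e\ge3/4$.

Fix $m$ with $(4mr+1)/m^2\le1/4$. Let $D\subset B_0$ be a finite tensor product containing the coefficients of $u^ka$ and $u^kb$ for $|k|\le2mr$. Put $V=\bigoplus_{|k|\le2mr}Du^k$. For $\lambda,\mu\in\mathbb R$, let $V_{\lambda,\mu}\subset V$ be the left $D$-submodule generated by
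$$u^k(a-\lambda),\quad u^k(b-\mu)\qquad(|k|\le(2m-1)r).$$
Write $D\cap V_{\lambda,\mu}=De_{\lambda,\mu}$ for a projection $e_{\lambda,\mu}$. Outside a proper algebraic subset of $\mathbb R^2$, the function $\operatorname{tr}e_{\lambda,\mu}$ is independent of $(\lambda,\mu)$. Choose an $m\times m$ grid outside that subset.

For polynomials $f_1,f_2$ of degree less than $m$, we have $f_1(a)f_2(b)\equiv f_1(\lambda)f_2(\mu)$ modulo $V_{\lambda,\mu}$. By Lagrange interpolation, a submodule of $V$ maps onto the direct sum of the modules $D/De_{\lambda,\mu}$ over the grid. Comparing dimensions in each summand of $D$ gives
$$m^2(1-\operatorname{tr}e_{\lambda,\mu})\le4mr+1.$$
This holds for every $(\lambda,\mu)$ outside the algebraic subset, which proves the claim.

We may thus assume that $T=\binom ab$ satisfies $ST=e$ for some row $S$, with $\operatorname{tr}e\ge3/4$. Put $E=e\oplus e$. For $Z\in EM_2(A)$ and $W\in EA^2(1-e)$, define
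$$\Psi(Z,W)=E(1+Z)(T+W+W^\dagger)\in EA^2,$$
where $W^\dagger$ is the entrywise adjoint. This is a smooth map of real Banach spaces. Its derivative at zero is $(Z,W)\mapsto ZT+W$. The derivative is onto, since every $C\in EA^2$ equals $(CS)T+C(1-e)$.

By Graves's theorem [Gra], a $C^1$ map with surjective derivative at a point is open at that point. Lemma 10.1 therefore gives arbitrarily small $(Z,W)$ for which $\Psi(Z,W)$ is left invertible. Then $T+W+W^\dagger$ is left invertible and has self-adjoint entries. ∎
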